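\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\pr}{\mathsf{p}}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{A triangulation theorem for hyperdefinable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be definable in an o-minimal expansion of a field, and let $E$ be a bounded type-definable equivalence relation on $X$. We prove that if $E$ is externally definable, then $X/E$ is a finite polyhedron of dimension at most $\dim(X)$. In fact $X/E$, with all its induced structure, is a compact definable set in an o-minimal expansion of the real field. For definably compact manifolds and continuous projections with definably connected fibers, we deduce that $\dim(X)=\dim_\R(X/E)$ holds at every point if and only if topological compact domination holds, if and only if the generic fibers are contractible. No group is assumed. As an application, compact Gromov--Hausdorff limits of uniformly definable metric spaces are polyhedra.
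\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix an o-minimal expansion $M$ of a real closed field, $\kappa$-saturated for a strong limit cardinal $\kappa$ larger than the language. \textbf{Definable} means definable in $M$ with parameters, and \textbf{small} means of size less than $\kappa$. Small intersections and small unions of definable sets are called \textbf{type-definable} and \textbf{$\bigvee$-definable}. A subset of $M^n$ is \textbf{externally definable} if it is the trace of a set definable in an elementary extension of $M$.

Let $E$ be a type-definable equivalence relation on a definable set $X$, and suppose that $E$ is \textbf{bounded}, that is, $X/E$ is small. Write $\pr:X\to X/E$ for the projection. The sets with type-definable preimage are the closed sets of a compact Hausdorff topology on $X/E$, the \textbf{logic topology}.

The best understood case is the quotient $G/G^{00}$ of a definably compact group, the subject of \textbf{Pillay's conjectures} \cite{Pil}. It is a Lie group \cite{BOPP}, it has the dimension of $G$ \cite{HPP}, and it compactly dominates $G$ \cite{HP,HPP2}. Achille and Berarducci \cite{AB} showed that part of this picture does not need a group. If $X/E$ is triangulable and the fibers of $\pr$ are contractible in a suitable sense, they prove that $X$ and $X/E$ have the same homotopy groups. If moreover both spaces are manifolds, the fibers are intersections of balls, and a topological form of compact domination holds, they prove that the dimensions agree. In their work the triangulability of the quotient and compact domination are hypotheses. For $G/G^{00}$ both are supplied by the theory of groups.

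We obtain them from one model-theoretic condition: that $E$ be externally definable. Some condition is necessary. Composing the standard part map of $[0,1]$ with a space-filling curve, one gets any Peano continuum as a quotient. External definability holds for the kernel of the standard part map and for $G^{00}$ \cite[\S8]{HP}. It also holds for logarithmic relations, such as $\bigwedge_n\, a^{-1/n}<x/y<a^{1/n}$ on $[1,a]$ with $a$ infinite. Our main result, Theorem A (\ref{thm:A}), says that under this condition alone
\[
X/E\ \text{ is a finite polyhedron, and }\ \dim_\R(X/E)\le\dim(X).
\]
More precisely, $X/E$ is homeomorphic to a compact set definable in an o-minimal expansion $\RR$ of the real field, in such a way that the images of all definable subsets of all powers of $X$ become $\RR$-definable. Nothing is assumed on the fibers, and $\pr$ need not be continuous.

In Theorem B (\ref{thm:B}) we take $X$ definably compact and $\pr$ continuous, and show that $\pr$ is locally a product over a dense open set. Theorem C (\ref{thm:C}) concerns manifolds and connected fibers. It says that equality of dimensions, topological compact domination and contractibility of the generic fibers are \emph{equivalent}. So, for externally definable $E$, the homotopy theorem of \cite{AB} needs only its hypothesis on the fibers. The same is true of the dimension theorem for definably compact manifolds, where compact domination becomes a conclusion.

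The closest earlier results are the following. Hrushovski and Pillay \cite{HP} introduced the method of studying $G/G^{00}$ in the expansion of $M$ by externally definable sets. They used the group structure to show that the induced structure is built from finitely many o-minimal ones. Walsberg \cite{Wal19} considered quotients by relations which are both type-definable and externally definable in NIP structures. Assuming a definable basis for the uniformity, he proved that the induced structure is strongly noiseless: a definable set either has interior in another one or is nowhere dense in it. For the standard part map, definability and triangulation results are in \cite{vdD05,DM}, and limits of subanalytic inner metrics are studied in \cite{BL}. The external definability of $G^{00}$ relies on \cite{BOPP}, so we do not claim a new proof of that theorem.

The plan is as follows. In Sections 2 and 3 we show that $E$ has definable approximations of bounded complexity. In Section 4 we decompose $X/E$ into towers of o-minimal arcs. In Section 5 we prove that an arc is generically linear or a piece of the residue field. Sections 6 and 7 derive definable choice, a dimension theory and a differential calculus. The resulting charts are only local, and infinitely many may be needed. In Section 8 we replace them by finitely many, by integrating along the arcs. Sections 9, 10 and 11 contain Theorems A, B and C.

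\section{Externally definable sets}

Let $N$ be the expansion of $M$ by all externally definable sets. It has quantifier elimination, so its theory is weakly o-minimal \cite{BP,She}.

\begin{fact}[\cite{ADHMS}]\label{fact:atoms}
In a model of a weakly o-minimal theory, $r$ members of a fixed definable family of sets of $m$-tuples generate a Boolean algebra with $O(r^m)$ atoms.
\end{fact}

\begin{fact}\label{fact:nip}
The following hold in $M$.
\begin{enumerate}
\item \cite{CS} If $W$ is externally definable, there is a formula $\theta(x,w)$ such that each finite subset of $W$ lies in some $\theta(M,d)\subseteq W$ with $d$ in $M$.
\item \cite{CK,Dol,SS} A formula which does not divide over $M$ belongs to a global $M$-definable type.
\item \cite{vdD05,CY} Given $\theta(x,w)$, the sets $\theta_q=\{x:\theta(x,w)\in q\}$, for $q(w)$ a definable type over $M$, lie in one definable family.
\item \cite{Mat} For each definable family there are $k,K\in\mathbb N$ with the following property. If $D_1,\dots,D_r$ are members, and any $k$ points of a set $D$ lie in a common $D_j$, then at most $K$ of the $D_j$ suffice to cover $D$.
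\end{enumerate}
\end{fact}

A set is \textbf{uniformly type-definable} if it is the intersection of a small downward directed subfamily of a definable family.

\begin{prop}\label{prop:uniform}
A type-definable set is externally definable if and only if it is uniformly type-definable.
\end{prop}

\begin{proof}
A directed intersection of instances of one formula is the trace of an instance with parameters in an ultrapower. For the converse, let $W$ be the complement of the given set. It suffices to find a definable family such that each definable $D\subseteq W$ lies in a member contained in $W$.

Take $\theta$ from Fact \ref{fact:nip}(1), and take $k,K$ from (4) for the family in (3). Put $\psi(w,\bar x)=\bigwedge_{j\le k}\theta(x_j,w)$, and let $\ell$ exceed the number of alternations of $\psi$ along any indiscernible sequence of $\bar x$'s. The set of $d$ with $\theta(M,d)\subseteq W$ is $\bigvee$-definable. By saturation it has a definable subset $G$ such that any $k\ell$ points of $D$ lie in some $\theta(M,d)$ with $d\in G$.

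Let $\bar x$ be a point of $D^k$ in an elementary extension. Then $w\in G\wedge\psi(w,\bar x)$ does not divide over $M$. Otherwise, along a dividing sequence indexed by $\mathbb Q$, some $w\in G$ would satisfy at least $\ell$ but only finitely many instances, and so alternate too often. By (2) and compactness there are definable types $q_1,\dots,q_r$ on $G$ such that any $k$ points of $D$ lie in a common $\theta_{q_j}$. Each $\theta_{q_j}$ is contained in $W$, and by (4) at most $K$ of them cover $D$.
\end{proof}

\section{Tame quotients}

\begin{defn}
A \textbf{tame quotient} is a space $Y=X/E$, with $X$ definable and $E$ bounded, type-definable and externally definable.
\end{defn}

Finite products of tame quotients are tame. We use freely that $\pr(D)$ is closed for $D$ definable, and that if $D\supseteq\pr^{-1}(y)$ then $D$ contains the preimage of a neighbourhood of $y$ \cite[\S3]{AB}.

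We call \textbf{external} the sets and maps definable with parameters in $N^{\rm eq}$. Fix a sufficiently saturated and homogeneous $\NN\succ N^{\rm eq}$, with the elements of $N^{\rm eq}$ named. These elements are called \textbf{standard}. The words \textbf{defined over $A$} and the symbol $\dcl$ refer to $\NN$. A \textbf{tame tuple} is a point in $\NN$ of a tame quotient. External sets are evaluated in $\NN$ when we discuss tuples and types. Statements about real topology or analysis refer to their standard points.

\begin{lem}\label{lem:hyper}
Let $X/E$ be tame and let $(D_s)_{s\in S}$ be a definable family of subsets of $X$. Then the quotient of $S$ by the relation $\pr(D_s)=\pr(D_{s'})$ is tame.
\end{lem}

\begin{proof}
The relation is external and has at most $2^{|X/E|}$ classes. Write $E=\bigcap_iE_i$ as a directed intersection of definable sets. By saturation, $\pr(D_s)\subseteq\pr(D_{s'})$ if and only if $D_s\subseteq E_i[D_{s'}]$ for all $i$. So the relation is type-definable.
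\end{proof}

\begin{cor}\label{cor:ent}
If $Y$ is tame, there is an external family $(U_a)_{a\in P}$, indexed by a subset of a tame quotient, which is a basis of symmetric closed neighbourhoods of the diagonal of $Y^2$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:uniform} the $E_i$ can be taken symmetric and in one definable family. Apply Lemma \ref{lem:hyper} to this family of subsets of $X^2$, and keep the images of the symmetric members containing $E$. By saturation they form a basis.
\end{proof}

\section{Arcs}

Let $Y=X/E$ be tame and let $\gamma:M\to X$ be definable. Denote by $J_\gamma$ the ordered set of maximal convex subsets of $M$ on which $\pr\circ\gamma$ is constant.

\begin{lem}\label{lem:J}
The order $J_\gamma$ is compact and has finitely many pairs of consecutive elements. Its external subsets are finite unions of points and intervals. The induced map $J_\gamma\to Y$ is continuous with finite fibers. All these finite numbers are bounded in families.
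\end{lem}

\begin{proof}
The fibers are finite by weak o-minimality, so $J_\gamma$ is small. A gap or a missing endpoint would give a consistent type over a set of representatives which is omitted in $M$. So $J_\gamma$ is compact, and weak o-minimality gives the description of its external subsets.

The elements of $J_\gamma$ are type-definable subsets of $M$. If two are consecutive, the cut between them is definable by saturation, so the first has a maximum or the second has a minimum. The set of all such maxima and minima is external and small, hence finite.

For continuity, let $Z\subseteq M$ be the preimage of a closed subset of $Y$, and let $j\in J_\gamma$ be a limit, say from below, of classes contained in $Z$. By saturation $Z$ has a point which is above the representatives of all classes less than $j$, and not above that of $j$. This point lies in $j$, so $j\subseteq Z$. The bounds are uniform because the theory of $N$ is weakly o-minimal.
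\end{proof}

The definition of $J_\gamma$ makes sense in $\NN$, when $\gamma$ belongs to a definable family and has parameters in $\NN$.

\begin{defn}
An \textbf{arc} in $Y$ is the injective image $L$ of a non-empty open interval of some $J_\gamma$ which is dense and without endpoints. We give $L$ the order of the interval, and denote its ends by $\pm\infty$. An arc is \textbf{standard} if it is external. It then comes with an external weakly increasing surjection $\pi:C\to L$, where $C\subseteq M$ is convex.
\end{defn}

To be an arc through a given family of maps $\gamma$ is a first-order condition. Hence an arc defined over a tuple $w$ is the member $L_w$ of an external family of arcs. By Lemma \ref{lem:J}, finitely many arcs placed end to end, with separating points, form an o-minimal structure under all the relations definable in $\NN$. We can thus use monotonicity, cell decomposition, uniform finiteness and exchange for products of arcs.

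\begin{rem}\label{rem:ends}
Every arc $L$ has the following properties.
\begin{enumerate}
\item For each $a\in P$, some non-empty initial segment $I$ of $L$ has $I^2\subseteq U_a$.
\item For all $y\in L$ but at most one, and all $y_0<y$ in $L$, there is $a\in P$ with $U_a[y]\cap L\subseteq(y_0,+\infty)$.
\end{enumerate}
For standard arcs this follows from Lemma \ref{lem:J}, the possible exception being the limit in $Y$ of the left end. Both statements are first-order, so they hold in general.
\end{rem}

\begin{lem}\label{lem:count}
Let $D$ be definable of dimension at most $m$. The image of an external partial map from $D$ to a product of $m+1$ standard arcs contains no open box.
\end{lem}

\begin{proof}
We may assume $D=M^m$. Cutting each side of the box at $r$ points, we would get $(m+1)r$ members of an external family with at least $r^{m+1}$ atoms. This contradicts Fact \ref{fact:atoms}.
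\end{proof}

\begin{lem}\label{lem:lift}
Let $D\subseteq X$ be definable, let $\pi:C\to L$ be a standard arc, and let $g:\pr(D)\to L$ be external and continuous. Then $g$ has a definable \textbf{lift} $f:D\to C$, meaning that $\pi\circ f=g\circ\pr$.
\end{lem}

\begin{proof}
The graph of $g$ is compact, so $\{(x,u)\in D\times C:\pi(u)=g(\pr(x))\}$ is type-definable. It is also external. Write it as a directed intersection of uniformly definable sets $\Gamma_i$. Definable choice gives uniformly definable functions on $D$ with graphs inside the $\Gamma_i$. By saturation one function of that family has its graph inside all of them.
\end{proof}

\begin{lem}\label{lem:tower}
Let $Y=X/E$ be tame, with $\dim(X)\le m$ and $m\geq1$. There are tame quotients $Y_0=\{*\},Y_1,\dots,Y_m=Y$ and external families $(Z_i(t))_{t\in Y_{i-1}}$ covering $Y_i$, such that each $Z_i(t)$ is a finite union of points and arcs defined over $t$.
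\end{lem}

\begin{proof}
Pulling $E$ back along a definable surjection, we may assume $X=M^m$. For $s\in M^{m-1}$ let $\gamma_s(u)=(s,u)$. Call the preimages of $y\in Y$ in $J_{\gamma_s}$ the \emph{visits} to $y$. Their number is bounded by some $k$. Apply Lemma \ref{lem:hyper} to the sets
\[
D_s=\{(\gamma_s(u_1),\dots,\gamma_s(u_{4k})):u_1\le\dots\le u_{4k}\}.
\]
We get a tame quotient $Y_{m-1}$ of $M^{m-1}$. The class $t$ of $s$ records which words of length at most $4k$ in the alphabet $Y$ can be read along $\pr\circ\gamma_s$. In particular it determines the image $Z_m(t)$ of this map.

There are at least $j$ visits to $y$ exactly when one can read $j$ copies of $y$ separated by letters different from $y$. The $j$-th visit to $y$ is no later than the $j'$-th last visit to $y'$ exactly when one can read such a word for $(y,j)$ followed by one for $(y',j')$. So, naming the $j$-th visit to $y$ by $(y,j)$, we obtain a copy of the order $J_{\gamma_s}$ defined over $t$. Cut it at finitely many points of $\dcl(t)$ into dense intervals on which $j$ is constant. This decomposes $Z_m(t)$ as required, and we conclude by induction on $m$.
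\end{proof}

A \textbf{tower} is a sequence $t_1,\dots,t_m$ of tame tuples in which each $t_i$ lies in $\dcl(t_{<i})$ or on an arc defined over $t_{<i}$. By the lemma, every tame tuple is the last entry of a tower.

The arcs of a family could a priori be unrelated to each other. The next lemma rules this out, using the fact that one infinitesimal $U_a$ cuts all of them at once.

\begin{lem}\label{lem:descent}
Let $(L_w)_{w\in W}$ be an external family of arcs in $Y$, let $W_0$ be a set of standard points of $W$, and let $\mathcal V$ be a set of standard arcs. Suppose that for each $w\in W_0$ some non-empty initial segment of $L_w$ injects externally into a member of $\mathcal V$.

Then there are a finite product $B$ of members of $\mathcal V$, an external partial map $f(w,b)\in L_w$ on $W\times B$, and a point $b^*$ of $B$ in $\NN$, such that for every $w\in W_0$ the point $f(w,b^*)$ is below all the standard points of $L_w$. In particular $f(w,B)$ is coinitial in $L_w$ for $w\in W_0$.
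\end{lem}

\begin{proof}
Choose $a\in P$ in $\NN$ with $U_a$ contained in all the standard $U_{a'}$, and put
\[
g(w)=\sup\{y\in L_w:(-\infty,y)^2\subseteq U_a\}.
\]
For $w$ standard, Remark \ref{rem:ends}(1) shows that $g(w)$ is a point of $L_w$ below all the standard ones. By Lemma \ref{lem:count}, independent tuples from $\dcl(a)\cap\bigcup\mathcal V$ have bounded length. Let $b^*$ be a maximal one. Then $g(w)\in\dcl(b^*)$ for each $w\in W_0$. We must make this uniform in $w$.

Let $t_1,\dots,t_m=a$ be a tower. By downward induction we find families of finite sets $F_i(w)\subseteq L_w$, defined over $b^*t_{\le i}$, with $g(w)\in F_i(w)$ for $w\in W_0$. Start with $F_m(w)=\{g(w)\}\cap L_w$. If $t_i\in\dcl(b^*t_{<i})$, take $F_{i-1}=F_i$.

Otherwise let $t_i$ vary over its arc $L$. We get sets $F_i(w,t')$ for $t'\in L$, which we may assume to be of bounded finite size. Let $F_{i-1}(w)$ consist of the points lying in $F_i(w,t')$ for all $t'$ in some interval. It is finite by the monotonicity theorem. For $w\in W_0$, the set of $t'$ with $g(w)\in F_i(w,t')$ is defined over $b^*t_{<i}$ and contains $t_i$, so it contains an interval. Thus $g(w)\in F_{i-1}(w)$. Finally put $f(w,b^*)=\min F_0(w)$.
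\end{proof}

\section{Short intervals}

The standard part map $M\to[-\infty,+\infty]$ is the projection onto a tame quotient. Its finite part is a standard arc $\kk$, the \textbf{residue field}, whose standard points are the real numbers. The external relations on $\kk$ form an o-minimal expansion $\kk_{\rm ind}$ of the real field.

\begin{defn}
A \textbf{linear interval} is a standard arc $V$, identified as an order with $(-1,1)\subseteq\R$, such that the relation $x+y=z+w$ is external, and each external function from an open subset of $V^n$ to $V$ is locally affine on a dense set. A \textbf{short interval} is $\kk$ or a linear interval. A \textbf{short box} is a finite product of short intervals.
\end{defn}

\begin{fact}[\cite{PS}]\label{fact:PS}
A saturated o-minimal structure with non-trivial pregeometry defines a group interval. For any definable group interval $I$, either a subinterval carries a definable real closed field with the given order, or the structure induced on $I$ is that of an interval in an ordered vector space. In the second case definable functions are locally affine on dense sets.
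\end{fact}

\begin{fact}[\cite{HO}]\label{fact:HO}
A densely ordered sort of a saturated structure which is o-minimal under all the relations definable with parameters is stably embedded.
\end{fact}

We compare two fields by differentiating, an idea which goes back to \cite{OPP}. For fields interpretable in power bounded $T$-convex valued fields see \cite{HHP}. Here we have no growth condition, so we argue directly with lifts.

\begin{lem}\label{lem:field}
Let $\pi:C\to F$ be a standard arc carrying an external real closed field with the given order. Then some interval of $F$ injects externally into $\kk$.
\end{lem}

\begin{proof}
Being complete, $F$ can be identified with $\R$. By Lemma \ref{lem:lift} we have definable lifts $f(x,l,b)$ of $xl+b$ and $S(y_1,y_2,y_3)$ of $y_1+y_2+y_3$, on large boxes. Then
\[
\theta=S\bigl(f(x,l_1,b_1),f(x,l_2,b_2),f(x,l_3,b_3)\bigr)
\]
lifts $x\sum l_i+\sum b_i$. Let $H\subseteq F^7$ be the hyperplane $\sum l_i=0$.

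By Lemma \ref{lem:count}, the sets where $f$ and $S$ are not $C^1$ have images of dimension at most $2$ in $F^3$. Their pullbacks to $H$ are nowhere dense. Likewise the set where the sign of $\partial_x\theta$ is not locally constant has an image $\Sigma\subseteq F^7$ of dimension at most $6$. The closure of $\Sigma\setminus H$ meets $H$ in dimension at most $5$. So there is an open box $O$, centred on $H$, with $O\cap\Sigma\subseteq H$, over which all the functions composing $\theta$ are $C^1$. Over $O\setminus H$ the sign of $\partial_x\theta$ is constant along segments in the $x$ direction. It must therefore be the sign of $\sum\pi(l_i)$.

Fix a point $(x,l^0,b^0)$ over the centre of $O$ and put $y_i=f(x,l_i^0,b_i^0)$. Call $\pi(l_i)-\pi(l_i^0)$ the \emph{position} of $l_i$. All positions below are close to $0$. By the intermediate value theorem there are definable functions $b_i(l_i)$ with $f(x,l_i,b_i(l_i))=y_i$, staying over $O$. Put
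\[
u_i(l_i)=\partial_iS(y_1,y_2,y_3)\cdot\partial_xf(x,l_i,b_i(l_i)).
\]
By the chain rule, $\sum u_i(l_i)$ has the sign of the sum of the three positions, whenever that sum is non-zero.

Let $l,l',m,m'$ be values of the first variable, with positions $\alpha,\alpha',\beta,\beta'$. We claim that
\[
\alpha'-\alpha>\beta'-\beta\ \Longrightarrow\ u_1(l')-u_1(l)>u_1(m')-u_1(m).
\]
Choose reals $\delta\in(\beta'-\beta,\alpha'-\alpha)$, $q\in(-\alpha',-\alpha-\delta)$ and $q'\in(-\beta-\delta,-\beta')$. The triples $(\alpha',0,q)$ and $(\beta,\delta,q')$ have positive sum. The triples $(\alpha,\delta,q)$ and $(\beta',0,q')$ have negative sum. Realize $0,\delta$ by values of the second variable and $q,q'$ by values of the third. When we combine the four resulting inequalities, the terms in $u_2,u_3$ cancel, and the claim follows.

Now fix $l,l'$ with $\alpha<\alpha'$. By the claim $r=u_1(l')-u_1(l)$ is positive. Dividing $[\alpha,\alpha']$ into $n$ equal steps, we see that $u_1(m')-u_1(m)>r/n$ if $\beta'-\beta>(\alpha'-\alpha)/n$, and that the same holds with both inequalities reversed. Hence, for $m$ with position in $(\alpha,\alpha')$, the number $\st((u_1(m)-u_1(l))/r)$ is an injective function of $\pi(m)$.
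\end{proof}

\begin{prop}\label{prop:short}
Every standard arc $L$ has a subinterval which injects externally into a short interval.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:descent} to the arcs $(y,+\infty)$, $y\in L$, with $\mathcal V=\{L\}$. For each standard $y$, the point $f(y,b^*)$ is above $y$ and below all larger standard points. Thus $f(\cdot,b^*)$ is injective on the standard points and takes no standard value there.

Let $y^*$ realize over $b^*$ the limit of a non-principal ultrafilter on the standard points of $L$. It follows that $f(y^*,b^*)$ lies neither in $\dcl(b^*)$ nor in $\dcl(y^*)$. So the pregeometry of $L$ is non-trivial. By Fact \ref{fact:PS} and transfer, $L$ contains an external group interval. It is complete, hence isomorphic to a real one. Either its interior is linear, or Lemma \ref{lem:field} applies to a subinterval.
\end{proof}

\begin{cor}\label{cor:local}
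Let $(L_w)$ be an external family of arcs. There are a short box $B$ and an external partial map $f$ such that, for every $w$ in $\NN$ and all but finitely many $y\in L_w$, the set $f(w,y,B)$ is a coinitial subset of $(y,+\infty)$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:descent} to the arcs $(y,+\infty)\subseteq L_w$, with $\mathcal V$ the set of short intervals and $W_0$ as large as possible. For $w$ standard, Proposition \ref{prop:short} shows that the conclusion holds for a dense set of $y$. The set of $y$ for which it fails is external, hence finite of bounded size. This transfers to $\NN$.
\end{proof}

Let $f$ be a partial function from a short box to a short interval $V$, defined on a neighbourhood of $v$. If $V=\kk$, we call $f$ \textbf{smooth} at $v$ if near $v$ it depends only on the variables in $\kk$, and is $C^3$. If $V$ is linear, we ask that near $v$ it depend only on the linear variables, and be affine. These conditions are open and first-order, and they are preserved by composition. Maps between short boxes are smooth if their coordinates are.

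\begin{lem}\label{lem:smooth}
An external function from an open subset of a short box to a short interval is smooth on a dense set. In an external family of such functions, the partial derivatives at smooth points are external $\kk$-valued functions of the point and of the parameter.
\end{lem}

\begin{proof}
Let $g$ be an external homeomorphism from a subinterval of a short interval onto a subinterval of a linear one. On some box, $g((x+y)/2)$ is an affine function of $g(x)$ and $g(y)$. This is Pexider's equation, so $g$ is affine on a subinterval. The domain of $g$ therefore cannot lie in $\kk$, which carries nowhere affine external functions.

Now let $f$ be as in the statement. Any box in its domain contains one on which $f$ is continuous, and constant or strictly monotone in each variable. Each variable on which $f$ depends gives a homeomorphism between intervals, so it is of the same kind as the target. If the target is $\kk$, we use the o-minimality of $\kk_{\rm ind}$. If it is linear, we use these homeomorphisms to move all the variables into the target, and apply the definition of a linear interval.

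For target $\kk$, the derivatives are given by the usual formulas. Suppose the target is linear. By Fact \ref{fact:HO} and compactness we may assume that the parameter also ranges in a short box. By cell decomposition and the first part, applied jointly in the point and the parameter, only finitely many linear parts occur. Each is external near $0$, so it occurs on an external set.
\end{proof}

\section{Definable choice and dimension}

\begin{prop}\label{prop:choice}
A non-empty subset of a tame quotient, defined over $A$, has a point in $\dcl(A)$.
\end{prop}

\begin{proof}
For short boxes, choose the coordinates in turn, using midpoints and translations. Next consider an interval $(y,y')$ of a standard arc, defined over $A$. If each endpoint is standard or infinite, the interval has a standard point. Otherwise, by symmetry, $y$ is a non-standard point. Corollary \ref{cor:local} then gives $b\in B$ with $f(y,b)\in(y,y')$, and we can take $b\in\dcl(A)$. This proves the result for products of standard arcs.

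An arbitrary arc defined over $A$ is a member $L_w$ of an external family, with $w\in\dcl(A)$. Apply Lemma \ref{lem:descent} with all the standard parameters and all the standard arcs. By transfer $f(w,B)$ is non-empty, and by the previous case it meets $\dcl(A)$. In general, choose successively the entries $t_i\in Z_i(t_{i-1})$ of a tower ending in the given set.
\end{proof}

It follows that every tame tuple $z$ is interdefinable with a tower $t$. Deleting entries, we may take $t$ \textbf{reduced}, meaning that $t_i\notin\dcl(t_{<i})$ for all $i$. Put
\[
\dim(z/A)=\#\{i:t_i\notin\dcl(At_{<i})\}.
\]
Given two towers, this count is the same for $tt'$ and $t't$. Indeed we pass from one to the other by swapping adjacent entries, and exchange applies at each swap. Hence $\dim(z/A)$ is well defined, and $\dim(zz'/A)=\dim(z/A)+\dim(z'/Az)$. Types extend to larger sets without loss of dimension, one entry at a time.

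We say that $z$ is \textbf{independent} from $c$ if $\dim(z/c)=\dim(z)$. On tame tuples this has the usual properties of symmetry and transitivity. By Lemma \ref{lem:tower},
\begin{equation}\label{eq:dim}
\dim(z)\le\dim(D)\quad\text{whenever $D$ is definable and $z\in\pr(D)$.}
\end{equation}

Given a reduced tower $z=(y_1,\dots,y_d)$, fix external families containing its arcs. Call a set $Z$ \textbf{large} if $\exists^\infty y_1'\dots\exists^\infty y_d'\ (y'\in Z)$, where each $y_i'$ ranges over the arc indexed by $y'_{<i}$. By uniform finiteness this is a first-order condition in families. A finite union of non-large sets is non-large. Moreover $z$ is independent from $c$ exactly when every set defined over $c$ and containing $z$ is large.

\begin{prop}\label{prop:internal}
Let $z=(t,y)$ be a reduced tower with last entry $y\in L_t$. There is a tame $c$, independent from $z$, such that $y$ is interdefinable over $ct$ with a point of a short interval.
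\end{prop}

\begin{proof}
Take $f$ and $B$ from Corollary \ref{cor:local}. For almost all $y_1\in L_t$ the set $f(t,y_1,B)$ contains a maximal interval $(y_1,e(y_1))$. The function $e$ is defined over $t$, so it is continuous at $y$. Hence there is $y_0<y$ such that $y\in f(t,y_1,B)$ for all $y_1\in[y_0,y)$. By Remark \ref{rem:ends}(2) there is $a\in P$ with $U_a[y]\cap L_t\subseteq(y_0,+\infty)$. By Proposition \ref{prop:choice} we may take $y_0$ and $a=a(z)$ to be external functions of $z$.

For $c=(a',y'')\in P\times Y$ let $O_c=U_{a'}[y'']$. For $z'=(t',y')$ let $\chi(z',c)$ say that $y'\in O_c\subseteq U_{a(z')}[y']$. We claim that $\chi(z,c)$ holds for some $c$ independent from $z$.

Let $Z\ni z$ be an external set on which $a(\cdot)$ is defined, and work with its standard points. The sets
\[
Z_{a'}=\{z'\in Z:U_{a'}\circ U_{a'}\subseteq U_{a(z')}\}
\]
form a directed external family covering $Z$. By uniform finiteness, $Z$ has a finite subset such that any member of the family containing it is large. So some $Z_{a'}$ is large. Finitely many sets $U_{a'}[y'']$ cover the compact space $Y$. Therefore $\{z'\in Z:\chi(z',c)\}$ is large for some $c$. As $Z$ was arbitrary, compactness proves the claim.

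Let $y_1=\inf(O_c\cap L_t)$. It lies in $\dcl(ct)$, and $y_0\le y_1<y$ because $y\notin\dcl(ct)$. By Proposition \ref{prop:choice}, $y=f(t,y_1,b)$ for some $b\in B\cap\dcl(cty)$. By exchange, some coordinate of $b$ is interdefinable with $y$ over $ct$.
\end{proof}

\section{External manifolds}

We now put a differentiable structure around each tame tuple. A similar use of independent parameters, for interpretable sets in o-minimal structures, appears in \cite{Joh}.

A \textbf{chart at $z$} is an injection $\varphi$ of a set containing $z$ into a short box of dimension $\dim(z)$, defined over a tame $c$ independent from $z$. Charts exist, by Proposition \ref{prop:internal} and induction along a tower. The point $\varphi(z)$ is generic in the box over $c$. So every set defined over $c$ which contains it is a neighbourhood of it, and every map to a short box defined over $c$ at this point is smooth there (Lemma \ref{lem:smooth} and transfer).

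Two injections $\varphi,\varphi'$ into short boxes are \textbf{compatible at $z$} if $\varphi'\varphi^{-1}$ is smooth at $\varphi(z)$ and its inverse is smooth at $\varphi'(z)$. This relation is transitive, and it persists at nearby points. Any two charts at $z$ are compatible at $z$: compare both with a third, whose parameter is independent from $z$ together with the first two parameters.

\begin{defn}\label{def:manifold}
An \textbf{external manifold} of dimension $d$ is an external subset $S$ of a tame quotient, with an external family $(\varphi_z)_{z\in S}$ of injections of subsets of $S$ into a $d$-dimensional short box, such that for every $z\in S$ in $\NN$:
\begin{enumerate}
\item $\varphi_z(z)$ is defined, and for all $v$ close to it the point $z'=\varphi_z^{-1}(v)$ is defined and $\varphi_{z'}$ is compatible with $\varphi_z$ at $z'$;
\item for every tame $w$, some injection compatible with $\varphi_z$ at $z$ is defined over a tame tuple independent from $w$.
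\end{enumerate}
If $z\in S$ and $\dim(z)=d$, we say that $S$ is a manifold \textbf{around $z$}. The words \textbf{near $z$} then mean: on an external open subset of $S$ containing $z$.
\end{defn}

The standard points of $S$ form a real $C^3$ manifold, which we do not assume Hausdorff or second countable. Short boxes are external manifolds. So are products and external open subsets of external manifolds.

\begin{lem}\label{lem:exists}
There is an external manifold around every tame $z$.
\end{lem}

\begin{proof}
Let $\psi_c$ be a chart at $z$, where $c$ is a reduced tower and $(\psi_{c'})$ is an external family of injections. The set of $c'$ such that $\psi_{c'}$ is compatible at $z$ with the charts at $z$ is defined over $zc$ and invariant over $z$. So it is defined over $z$. Choose $c(z)\in\dcl(z)$ in this set, and put $\varphi_{z'}=\psi_{c(z')}$.

The set of $z'$ at which $\varphi_{z'}$ is compatible with $\psi_c$ is defined over $c$ and contains $z$. It is thus a neighbourhood of $z$ in the chart $\psi_c$, and (1) holds at $z$. The points satisfying (1) form an external set, which is open because compatibility persists at nearby points.

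Consider also the condition on $z'$ that the set of $c'$ with $\psi_{c'}$ compatible with $\varphi_{z'}$ at $z'$ be large, for the tower $c$. It is external, it holds at $z$, and it implies (2) at $z'$. Let $S$ be the interior of the set where both conditions hold. It contains $z$, since $\psi_c(z)$ is generic over $c$.
\end{proof}

A differential form or vector field on $S$ is \textbf{external} if its components at $z'$, in the coordinates $\varphi_{z'}$, are external $\kk$-valued functions of $z'$. By Lemma \ref{lem:smooth} its components are then uniformly external in any external family of compatible coordinates. So pullbacks by smooth external maps, and exterior derivatives of external $C^2$ forms, are external.

\begin{lem}\label{lem:generic}
Let $S$ be a manifold around $z$.
\begin{enumerate}
\item An external condition true of $z$ holds near $z$.
\item An external map $f$ sending $z$ to any point of an external manifold is smooth near $z$.
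\item An external form is $C^2$ near $z$.
\end{enumerate}
\end{lem}

\begin{proof}
By Definition \ref{def:manifold}(2), $\varphi_z$ is compatible with a chart $\varphi$ at $z$, defined over some $c$. Reading sets and forms in this chart gives (1) and (3). For (2), take compatible coordinates $\varphi'$ at $f(z)$ defined over some $c'$ independent from $zc$. Then $\varphi(z)$ is generic over $cc'$, so $\varphi'f\varphi^{-1}$ is smooth there. Now apply (1).
\end{proof}

\section{Pfaffian coordinates}

Let $\RR$ be the Pfaffian closure of $\kk_{\rm ind}$. We use only the following properties.

\begin{fact}[\cite{Spe}]\label{fact:pfaff}
The structure $\RR$ is an o-minimal expansion of $\kk_{\rm ind}$. If $\alpha,\beta$ are $\RR$-definable $C^1$ one-forms on an $\RR$-definable open set $\Omega\subseteq\R^n$, then every $C^1$ function $u:\Omega\to\R$ with $du=\beta+u\alpha$ is $\RR$-definable.
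\end{fact}

The coordinates in the next proposition need not be external.

\begin{prop}\label{prop:coordinates}
Let $z$ be tame of dimension $d$. There are a manifold $S$ around $z$, an open $C^2$ embedding $\lambda:S\to\R^d$, and external one-forms $\omega_1,\dots,\omega_d$ on $S$ with the following properties.
\begin{enumerate}
\item $\omega_j=d\lambda_j+\beta_j+\lambda_j\alpha_j$, where $\alpha_j,\beta_j$ are the pullbacks by $(\lambda_1,\dots,\lambda_{j-1})$ of $\RR$-definable $C^1$ forms on an open subset of $\R^{j-1}$.
\item Each external set containing $z$ contains an external open $S'\ni z$ such that $\lambda(S')$ is $\RR$-definable.
\item Each external function $S\to\kk$ is $\RR$-definable near $z$ in the coordinates $\lambda$.
\end{enumerate}
\end{prop}

Since the $\omega_j$ are a coframe, (3) extends to external forms.

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. We may replace $z$ by an interdefinable tuple, so let $z=(t,y)$ be a reduced tower with $y\in L_t$. Let $T$ be the manifold given by induction for $t$, with its coordinates and forms. We shrink $T$ around $t$ whenever needed.

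\emph{Case 1: some point $v$ of a short interval $V$ lies in $\dcl(z)\setminus\dcl(t)$.} Choose $V=\kk$ if possible. By exchange we may assume $y=v$. Take $S=T\times V$, $\lambda_d=v$ and $\omega_d=dv$. Then (1) is clear.

If $V\ne\kk$, then $\dcl(z)\cap\kk\subseteq\dcl(t)$ and (3) follows by induction. If $V=\kk$, an element of $\dcl(z)\cap\kk$ is the value at $v$ of a function on $\kk$ defined over $t$. By Fact \ref{fact:HO} and elimination of imaginaries in $\kk_{\rm ind}$, that function is coded in $\dcl(t)\cap\kk$. Again (3) follows.

\emph{Case 2: there is no such point.} Then (3) follows by induction. Let $S$ be a manifold around $z$. By Proposition \ref{prop:internal} there is a chart at $z$ of the form $(\varphi(t),v(t,y))$, where $\varphi$ is a chart at $t$, and $v$ is continuous and strictly monotone in $y$. After shrinking, $S$ lies over $T$ and has compatible coordinates of this product form at every point. So $S\to T$ is a submersion, whose fibers $S_{t'}$ are open subsets of the arcs $L_{t'}$ with the order topology.

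Near $z$ choose an external $C^2$ form $\omega$ which is positive along the fibers. For instance, up to sign, take at $z'$ the differential of a suitable coordinate of $\varphi_{z'}$. Let $\xi$ be the vector field along the fibers with $\omega(\xi)=1$. The external form $\iota_\xi d\omega$ vanishes on $\xi$, so it equals $\sum_{i<d}a_i\omega_i$ with $a_i$ external and $\kk$-valued. By the case hypothesis $a_i(z)\in\dcl(t)$. Shrinking $S$, we may thus assume that $\iota_\xi d\omega$ is the pullback of an external form $\alpha$ on $T$.

By Proposition \ref{prop:choice} choose $\sigma(t)\in\dcl(t)$ in the convex component of $y$ in $S_t$. By Lemma \ref{lem:generic} we may assume that $\sigma$ is a smooth section over $T$. Replace $S$ by the union of the components of the fibers which meet $\sigma$, and put
\[
\lambda_d(t',y')=\int_{\sigma(t')}^{y'}\omega,
\]
integrating along the fiber. Each segment $[\sigma(t'),y']$ is covered by finitely many product charts. This shows that the new $S$ is open and that $\lambda_d$ is $C^2$. Since $\lambda_d$ has positive derivative along the connected fibers, $\lambda$ is an open embedding.

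In these coordinates $\xi=\partial/\partial\lambda_d$ and $\omega=d\lambda_d+\eta$, where $\eta$ is a form on $T$ depending on $\lambda_d$. We have $\partial\eta/\partial\lambda_d=\iota_\xi d\omega=\alpha$, and $\eta=\sigma^*\omega$ at $\lambda_d=0$. Hence
\[
\omega=d\lambda_d+\sigma^*\omega+\lambda_d\,\alpha .
\]
The forms $\sigma^*\omega$ and $\alpha$ are external on $T$, so they are $\RR$-definable near $t$. This gives (1) with $\omega_d=\omega$.

It remains to prove (2) in both cases. An external set containing $z$ contains a band $\{(t',y'):t'\in T',\ e_1(t')<y'<e_2(t')\}$ through $z$. Here $\lambda(T')$ is $\RR$-definable, and each $e_i$ is a smooth external section of $S$ or an end of the fibers. For a section $e$, the function $u=\lambda_d\circ e$ satisfies
\[
du=e^*\omega_d-\beta_d-u\,\alpha_d,
\]
so it is $\RR$-definable near $t$ by Fact \ref{fact:pfaff}. In Case 1 the ends are constant, and we are done.

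In Case 2 we need the upper end only when $S_t$ has no point of $\dcl(t)$ above $y$. We show that $\lambda_d$ then tends to $+\infty$ along the fibers over a neighbourhood of $t$. The lower end is symmetric.

A product chart gives a smooth parametrization of a segment $[y,y^+]\subseteq S_t$ by a segment $[v_1,v_2]$ of a short interval. By Proposition \ref{prop:choice} there is such a parametrization defined over $z$. It pulls $\omega$ back to $h(v)\,dv$, with $h$ a $\kk$-valued function. The function $h$ is coded by points of short intervals: by Fact \ref{fact:HO} if its domain lies in $\kk$, and because it is piecewise constant otherwise. By the case hypothesis, $v_1$, $v_2$ and $h$ are defined over $t$.

Consider the points of $S_t$ which begin a segment with a parametrization from the same family and with the same $v_1,v_2,h$. They form a set defined over $t$ which contains $y$, and hence a final segment of $S_t$. The corresponding statement holds for all $t'$ near $t$. So in a standard fiber every sufficiently high point begins a segment of one fixed positive $\omega$-length. Thus $\lambda_d$ is unbounded above.
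\end{proof}

\begin{cor}\label{cor:embed}
For each tame quotient $Y$ one can choose an injection $h_Y$ of $Y$ into a power of $\R$ such that every external $Z\subseteq Y_1\times\dots\times Y_n$ has $\RR$-definable image under $\prod h_{Y_i}$. The dimension of the image is the maximum of $\dim(w)$ for $w\in Z$ in $\NN$.
\end{cor}

\begin{proof}
By compactness $Y$ is covered by finitely many manifolds $S_i$, with coordinates $\lambda^i$ as in Proposition \ref{prop:coordinates}. Put $h_Y(y)=(i,\lambda^i(y),0,\dots,0)$, where $i$ is least with $y\in S_i$.

Let $w\in Z$, and take $(S,\lambda)$ for $w$, with $S\subseteq Z$. Let $f$ be the projection to one of the factors. Near $w$ the index $i$ attached to the value of $f$ is constant, and $f$ is a smooth map to $S_i$. By (1) for $S_i$, the functions $u_j=\lambda_j^i\circ f$ satisfy
\[
du_j=f^*\omega_j-f^*\beta_j-u_j\,f^*\alpha_j .
\]
The form $f^*\omega_j$ is external, hence $\RR$-definable near $w$ in the coordinates $\lambda$. The forms $f^*\alpha_j$ and $f^*\beta_j$ are $\RR$-definable once $u_1,\dots,u_{j-1}$ are. By Fact \ref{fact:pfaff} and induction on $j$, all the $u_j$ are $\RR$-definable near $w$. So an external subset of $Z$ containing $w$ has an $\RR$-definable image of dimension $\dim(w)$. Finitely many such subsets cover $Z$.
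\end{proof}

\section{Theorem A}

From now on $E$ is a bounded type-definable equivalence relation on a definable set $X$, subject to one hypothesis.

\begin{assumption}\label{assA}
The relation $E$ is externally definable.
\end{assumption}

\begin{thm}[Theorem A]\label{thm:A}
Assume \ref{assA}. There is a homeomorphism $h$ from $X/E$ onto a compact $\RR$-definable subset of a power of $\R$ such that:
\begin{enumerate}
\item for every $n$ and every externally definable $D\subseteq X^n$, the set $h(\pr(D))$ is $\RR$-definable;
\item if $D$ is definable, then $\dim_\R(\pr(D))\le\dim(D)$.
\end{enumerate}
In particular $X/E$ is a finite polyhedron of dimension at most $\dim(X)$. It can be triangulated compatibly with the images of any finitely many definable subsets of $X$.
\end{thm}

Corollary \ref{cor:embed} takes care of the sets, and it remains to deal with the topology. The next lemma is a version for compact uniform spaces of Walsberg's theorem on definable metric spaces \cite{Wal15}. We need the following result.

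\begin{fact}[\cite{ATW}]\label{fact:curve}
In an o-minimal expansion of a field, a definable downward directed family of sets has a definable subfamily $(U_s)_{0<s<1}$ such that every member of the family contains $U_s$ for all small enough $s$.
\end{fact}

\begin{lem}\label{lem:affine}
Let $Y$ be an $\RR$-definable set with a compact Hausdorff topology $\tau$. Suppose that the diagonal has an $\RR$-definable basis of symmetric neighbourhoods. Then $(Y,\tau)$ is $\RR$-definably homeomorphic to a compact set with the euclidean topology.
\end{lem}

\begin{proof}
In this proof ``definable'' refers to $\RR$. We may assume that $Y$ is bounded. By Fact \ref{fact:curve}, after taking unions, there is a definable increasing basis $(U_s)_{s>0}$ with $U_1=Y^2$. In particular $\tau$ is metrizable.

A definable map from a cell to $(Y,\tau)$ is continuous off a subset of smaller dimension. Indeed, for each $n$ cover $Y$ by finitely many sets $U_{1/n}[y]$. The set of discontinuities is definable, and lies in the countable union of the boundaries of their preimages.

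We prove by induction on $d=\dim(Z)$ that each definable $Z\subseteq Y$ lies in the image of a continuous definable map $K\to(Y,\tau)$, with $K$ euclidean and compact. We may assume that $Z$ is a cell, that $d>0$, and that the inclusion $Z\to(Y,\tau)$ is continuous. Let $\rho:Z\to\R$ be the euclidean distance from the frontier $\partial Z$. The level set $Z_s=\rho^{-1}(s)$ has dimension less than $d$ for small $s$. Let $Y'$ be the intersection of the $\tau$-closures of the sets $\{\rho<s\}$, $s>0$.

We claim that $\dim(Y')<d$. Otherwise there is a continuous definable injection $[0,1]^d\to(Y',\tau)$. Given $m$, let $Q_{ij}$ be the image of the slice $x_i=j/m$, for $1\le i\le d$ and $1\le j\le m$. These sets are compact. So for some $\varepsilon$ the sets $U_\varepsilon[Q_{ij}]$ with the same $i$ are pairwise disjoint. Each of the $m^d$ intersections $\bigcap_iU_\varepsilon[Q_{i,j(i)}]$ is a definable neighbourhood of a point of $Y'$, so it meets $Z_s$ for all small $s$. Thus $dm$ members of a fixed definable family cut $Z_s$ into at least $m^d$ atoms. But the $Z_s$ are uniformly covered by boundedly many definable images of $\R^{d-1}$, so Fact \ref{fact:atoms} gives $O(m^{d-1})$. This proves the claim.

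Let $k':K'\to Y$ be given by induction for $Y'$. By compactness, the function $\delta(z)=\inf\{s:z\in U_s[Y']\}$ tends to $0$ with $\rho(z)$. Choose definably $r(z)\in K'$ with $(z,k'(r(z)))\in U_{\delta(z)+\rho(z)}$. Let $K\subseteq\overline Z\times K'$ be the euclidean closure of the graph of $r$. Send $(z,w)\in K$ to $z$ if $z\in Z$, and to $k'(w)$ if $z\in\partial Z$.

This map is continuous over $Z$, which is open in $\overline Z$. Given a closed neighbourhood $U$ of the diagonal, we have $(z,k'(w))\in U$ for all $(z,w)\in K$ with $z\in Z$ and $\rho(z)$ small enough. Indeed this holds on the graph of $r$ and passes to limits. So the map is also continuous over $\partial Z$, and the induction is complete.

We thus have a continuous definable surjection $K\to(Y,\tau)$. Its kernel is a closed definable equivalence relation on the compact set $K$. By \cite[Ch.~10, (2.15)]{vdD} the quotient exists as a compact definable set. It maps to $(Y,\tau)$ by a continuous bijection, which is a homeomorphism.
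\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Identify $Y=X/E$ with its image under $h_Y$. By Corollaries \ref{cor:ent} and \ref{cor:embed}, Lemma \ref{lem:affine} applies to the logic topology. Let $h$ be the resulting homeomorphism. Then (1) and (2) follow from Corollary \ref{cor:embed} and \eqref{eq:dim}. The last assertions follow from the triangulation theorem in $\RR$ \cite[Ch.~8]{vdD}.
\end{proof}

\begin{cor}
Fix an o-minimal expansion of the real field. Let $(X_i,d_i)_{i\in\mathbb N}$ be metric spaces. Suppose that the sets $X_i$ lie in one definable family and have dimension at most $n$, and that the relations $d_i(x,y)\le r$, for all $i$ and $r>0$, lie in one definable family. If the sequence converges in the Gromov--Hausdorff sense to a compact space $K$, then $K$ is homeomorphic to a finite polyhedron of dimension at most $n$.
\end{cor}

\begin{proof}
Let $M$ be a saturated elementary extension of a non-principal ultrapower. The given families yield a definable set $X$ and uniformly definable relations $E_r$, for rational $r>0$. Put $E=\bigcap_rE_r$. For each $r$, finitely many $E_r$-balls centred in the ultrapower cover $X$. So $E$ is bounded, and it is externally definable by Proposition \ref{prop:uniform}. The metric $\inf\{r:xE_ry\}$ is continuous on $X/E$, hence induces its topology. The ultralimit of the $X_i$, which is isometric to $K$, is a dense compact subspace. Hence $X/E\cong K$.
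\end{proof}

\section{Theorem B}

To describe the projection we also take into account the topology of $X$.

\begin{assumption}\label{assB}
The relation $E$ is externally definable, $X\subseteq M^k$ is closed and bounded, and $\pr:X\to X/E$ is continuous.
\end{assumption}

\begin{thm}[Theorem B]\label{thm:B}
Assume \ref{assB}. Every non-empty open subset of $X/E$ contains a non-empty open set $O$ for which there are:
\begin{enumerate}
\item a homeomorphism $g$ from $O$ onto a product $I_1\times\dots\times I_d$ of real open intervals;
\item convex sets $C_i\subseteq M$ with weakly increasing surjections $\pi_i:C_i\to I_i$;
\item a closed and bounded definable set $\Phi$, and a homeomorphism
\[
\pr^{-1}(O)\cong C_1\times\dots\times C_d\times\Phi
\]
which is the restriction of a definable homeomorphism, and which carries $g\circ\pr$ to $(u,x)\mapsto(\pi_1(u_1),\dots,\pi_d(u_d))$.
\end{enumerate}
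\end{thm}

We shall apply the o-minimal trivialization theorem to a lift of $g$, so we need the lift to be continuous.

\begin{lem}\label{lem:contlift}
Under \ref{assB}, the lift in Lemma \ref{lem:lift} can be chosen continuous.
\end{lem}

\begin{proof}
Each definable set containing $E$ is a neighbourhood of the diagonal of $X^2$. By definable compactness and saturation there is $\varepsilon>0$ in $M$ such that points of $X$ at distance less than $\varepsilon$ are equivalent.

Partition $D$ into cells on which a given lift $f$ is continuous. Each cell has a definable open neighbourhood with a definable retraction $r$ onto it, moving points by less than $\varepsilon$. On the trace of this neighbourhood on $D$, the map $f\circ r$ is a continuous lift. Glue these maps by a definable partition of unity. The result is a lift because the fibers of $\pi$ are convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
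By Theorem A, the given open set contains an external set $Z$ with non-empty interior which lies in a maximal open simplex, say of dimension $d$. If $d=0$, take for $O$ this isolated point and for $\Phi$ its preimage. Assume $d>0$.

By Corollary \ref{cor:embed}, $Z$ contains a tuple of dimension $d$. By Lemma \ref{lem:exists} there is then an external injection of an open subset of a $d$-dimensional short box into $Z$. Its set of discontinuities is external and meagre, as in the proof of Lemma \ref{lem:affine}. So it is continuous on a smaller box, and open there by invariance of domain. Its inverse is an external homeomorphism $g$ from an open set $O_1\subseteq X/E$ onto a product of standard arcs, which are real intervals. Let $\pi$ be the product of their presentations by convex subsets of $M$.

Choose a non-empty open $O_2$ with closure in $O_1$, and a definable $D$ with $\pr^{-1}(O_2)\subseteq D\subseteq\pr^{-1}(O_1)$. We may take $D$ closed, since $\pr(\overline D)=\pr(D)$. By Lemma \ref{lem:contlift}, $g$ has a continuous definable lift $f:D\to M^d$. By \cite[Ch.~9]{vdD}, $f$ is definably trivial over each cell of a decomposition of $M^d$.

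The cells of dimension less than $d$ have nowhere dense images under $\pi$, by Lemma \ref{lem:count}. Choose an open box $I\subseteq g(O_2)$ missing these images. The set $\pi^{-1}(I)$ is convex, so it lies in a single open cell. Put $O=g^{-1}(I)$. Then $\pr^{-1}(O)=f^{-1}(\pi^{-1}(I))$, and the trivialization gives (3), with $\Phi$ a fiber of $f$.
\end{proof}

\section{Theorem C}

Following \cite{AB}, we say that $X$ is \textbf{topologically compactly dominated} by $X/E$ if $\pr(D)\cap\pr(X\setminus D)$ has empty interior for every definable $D\subseteq X$. A fiber is \textbf{definably connected} if it has no partition into two non-empty relatively definable open sets.

\begin{assumption}\label{assC}
In addition to \ref{assB}, $X$ is a definable manifold of dimension $n$ at every point, and the fibers of $\pr$ are definably connected.
\end{assumption}

\begin{thm}[Theorem C]\label{thm:C}
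Under \ref{assC} the following are equivalent.
\begin{enumerate}
\item The polyhedron $X/E$ has dimension $n$ at every point.
\item $X$ is topologically compactly dominated by $X/E$.
\item Over a dense open subset of $X/E$, each fiber is the intersection of a decreasing sequence of definable open $n$-balls.
\item Over a dense subset of $X/E$, each fiber is the intersection of a decreasing sequence of definably contractible sets.
\end{enumerate}
\end{thm}

\begin{proof}
Consider all the sets $O$ as in Theorem B, with their $d$ and $\Phi$. Their union is open and dense. Since $\pr^{-1}(O)$ is open in $X$, the product of $\Phi$ with a $d$-dimensional open box is an $n$-manifold. So $\Phi$ has dimension $e=n-d$ at every point. It is definably connected because the fibers are. Hence $\Phi$ is a point exactly when $e=0$, and (1) says that this happens for every $O$.

Assume (1). The fibers over $O$ correspond to the sets $\prod_i\pi_i^{-1}(v_i)$, which are intersections of decreasing sequences of open boxes. This gives (3), and (3) implies (4). For (2), the connectedness of the fibers gives $\pr(D)\cap\pr(X\setminus D)\subseteq\pr(\delta D)$, where $\delta D$ is the boundary of $D$ \cite[Prop.~7.4]{AB}. By Theorem A this set has dimension less than $n$, so it has empty interior.

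Suppose now that (1) fails, so that $e>0$ for some $O$. Fix $x\in\Phi$. Some definable $D$ meets $\pr^{-1}(O)$ in the set corresponding to $\prod_iC_i\times\{x\}$. The images of $D$ and of its complement both contain $O$, so (2) fails.

Finally, triangulate $\Phi$. As its product with a box is a manifold, local homology shows that each $(e-1)$-simplex is a face of exactly two $e$-simplexes. The sum of the $e$-simplexes is thus a non-zero class in $H_e(\Phi;\mathbb Z/2)$, and $\Phi$ is not definably contractible. If (4) held, saturation would give $y\in O$ and a definably contractible $B$ with $\pr^{-1}(y)\subseteq B\subseteq\pr^{-1}(O)$. The identity of $\Phi$ would then factor definably through $B$, a contradiction.
\end{proof}

\begin{cor}
Let $E$ be bounded, type-definable and externally definable. Suppose that each fiber of $\pr$ is the intersection of a decreasing sequence of definably contractible open sets.
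\begin{enumerate}
\item For every open $O\subseteq X/E$ and every $i$, we have $\pi_i^{\rm def}(\pr^{-1}(O))\cong\pi_i(O)$.
\item If $X$ is a closed and bounded definable $n$-manifold, then $\dim_\R(X/E)=n$, and $X$ is topologically compactly dominated by $X/E$.
\end{enumerate}
\end{cor}

\begin{proof}
Statement (1) is \cite[Theorem B]{AB}. Its only other hypothesis is the triangulability of $X/E$, which holds by Theorem A. For (2), the map $\pr$ is continuous by \cite[Prop.~3.4]{AB}, and its fibers are definably connected by saturation. So Theorem C applies, and its condition (4) holds.
\end{proof}

\end{document}
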